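\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Blow-up with a strain of bounded deformation]{Type I blow-up for the Navier-Stokes equations with a linear strain of bounded deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract} We consider solutions of the unforced three-dimensional Navier-Stokes equations that are the sum of a linear strain and a field of finite energy. In the singular Burgers vortex, blow-up occurs because the imposed strain stretches the fluid by an infinite factor. We show that no such stretching is needed. Every large multiple of a Schwartz vorticity with nonzero impulse is driven to a one-point Type I singularity by an oscillating strain whose total deformation stays bounded. The energy of the perturbation stays bounded as well. The singularity consists of a sequence of vortex rings, each of which generates a smaller one.

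\section{Introduction}

A vortex placed in a straining flow is stretched, and its vorticity grows. The usual way to isolate this effect is to look for solutions of the Navier-Stokes equations
\begin{equation}\label{ns}
\partial_tV-\Delta V+V\cdot\nabla V+\nabla P=0,\qquad\nabla\cdot V=0,\qquad\bx\in\R^3,
\end{equation}
of the form $V=S(t)\bx+v$, with $S(t)$ symmetric and trace-free. The linear part is a potential flow, maintained by a quadratic pressure, and $v$ solves
\begin{equation}\label{nsv}
\partial_tv-\Delta v+S\bx\cdot\nabla v+Sv+v\cdot\nabla v+\nabla p=0,\qquad\nabla\cdot v=0.
\end{equation}
The stretching accumulated by the strain is the \emph{deformation} $F(t)$, defined by $F'=SF$, $F(0)=I$.

For a constant axisymmetric strain, \eqref{nsv} is solved by the Burgers vortex \cite{Bu}, whose three-dimensional stability was proved by Gallay-Maekawa \cite{GM}. Moffatt \cite{Mo} (see also Ohkitani-Okamoto \cite{OO}) found that for $\mu>1$ the strain $S=\frac{\mu}{T-t}\operatorname{diag}(-\frac12,-\frac12,1)$ carries the singular Burgers vortex
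\[
\nabla\times v=\frac{\alpha(\mu-1)}{4\pi(T-t)}\exp\Big(-\frac{(\mu-1)(x^2+y^2)}{4(T-t)}\Big)\,e_3 .
\]
Maekawa-Miura-Prange \cite{MMP} proved that this blow-up is stable, and noted that the mechanism comes from the singular strain. In fact $|F|$ grows like $(T-t)^{-\mu}$, and the nonlinear term of the vorticity equation vanishes identically on this solution. Moreover $v$ has infinite energy and becomes singular on a whole line. We ask whether a vortex of finite energy can concentrate by its own induction when the imposed flow produces no net stretching.

It is convenient to use coordinates that move with the strain, as in Lundgren \cite{Lu}. Set $\omega(\bx,t)=F^{-1}(\nabla\times v)(F\bx,t)$ and $h=(F^\top F)^{-1}$. Then \eqref{nsv} becomes
\begin{equation}\label{vor}
\partial_t\omega=\Delta_h\omega+\nabla\times(K_h\omega\times\omega),\qquad\Delta_h=\textstyle\sum h^{ij}\partial_i\partial_j,
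\end{equation}
where $u=K_h\omega$ is the decaying divergence-free field with $\nabla\times(h^{-1}u)=\omega$. This is the Navier-Stokes system for the flat metric $h(t)^{-1}$. Conversely, every smooth path $h(t)$ of positive matrices with $\det h=1$ and $h(0)=I$ arises in this way: solve $F'=-\frac12Fh'h^{-1}$ and put $S=-\frac12Fh'F^\top$.

If $F$ is bounded, the metric stays uniformly equivalent to the Euclidean one. The linear part of \eqref{vor} then obeys the maximum principle, so only the nonlinear term can produce a singularity. Our main theorem says that it can do so from all large multiples of a generic datum.

\begin{theorem}[blow-up with bounded deformation]\label{main}
Let $\omega_0$ be a divergence-free Schwartz field with $\int\bx\times\omega_0\,d\bx\neq0$. There is $A_0$ with the following property. For every $A\ge A_0$ there exist $T,C\in(0,\infty)$, $\bx_0\in\R^3$ and a smooth strain $S$ on $[0,T)$ such that the solution of \eqref{nsv} with initial vorticity $A\omega_0$ is smooth on $[0,T)$ and satisfies the following.
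\begin{enumerate}
\item[(i)] $|S(t)|\le C(T-t)^{-1}$ and $|F(t)|+|F(t)^{-1}|\le C$. Moreover $F(t_n)$ is a rotation along a sequence $t_n\uparrow T$.
\item[(ii)] With $d=|\bx-F(t)\bx_0|+\sqrt{T-t}$, we have $|v|\le Cd^{-1}$ and $|\nabla\times v|\le Cd^{-2}$, while
\[
\|v(t)\|_{L^\infty}\ge C^{-1}(T-t)^{-1/2},\qquad\|\nabla\times v(t)\|_{L^\infty}\ge C^{-1}(T-t)^{-1}.
\]
\item[(iii)] $\sup_{t<T}\|v(t)\|_{L^2}^2+\int_0^T\|\nabla v\|_{L^2}^2\,dt<\infty$.
\end{enumerate}
The same holds for every divergence-free Schwartz vorticity that is close enough to $A\omega_0$ in the norm $\sup\jb{\bx}^{11/10}|\cdot|$.
\end{theorem}

\begin{remark}
(1) The last statement includes data with $v(0)\in C_c^\infty$, obtained by cutting off the stream function far away.

\noindent(2) The strain depends on the datum. It is singular at time $T$ and it exchanges energy with $v$. The bound on $F$ is large and not explicit. The theorem therefore says nothing about the case $S=0$, nor about stability for a fixed $S$.

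\noindent(3) Blow-up with a smooth body force, at a rate faster than Type I, was recently constructed by OpenAI; see the exposition of Lei-Ren \cite{LR}. Alp\"oge and Buckmaster have announced a computer-assisted, discretely self-similar blow-up with $S=0$ and no force, for suitably chosen data. We rely on the account in \cite{NGS}, according to which the certificate had not yet been released. Theorem \ref{main} uses neither work, needs no computer assistance, and does not require specially prepared data.
\end{remark}

When $h$ is very anisotropic and the Reynolds number is large, \eqref{vor} reduces to two explicit operations: diffusion in one direction, and a shear determined by line integrals of the vorticity. We combine them into a cycle. A weak short wave on a vortex ring is amplified and focused, and its Reynolds stress creates a much smaller ring with the same circulation. The new ring bends the wave, and the bent wave leaves behind a tiny oscillation in a transversal direction. This oscillation is the seed of the next wave. After three generations all lengths have shrunk by the same factor, so the metrics that are needed stay in a compact set.

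Several ingredients have classical sources. Waves on linear flows and their parametric amplification go back to Craik-Criminale \cite{CC} and to the elliptical instability \cite{Ke}. The mean flow of a wave is its pseudomomentum \cite{AM}, and wave stresses are also central in \cite{LR}. Enlarging a control system by its singular limits is the strategy of Agrachev-Sarychev \cite{AS}. The idea of a self-reproducing configuration is taken from Tao \cite{T1}, who also obtained inviscid blow-up for modified Biot-Savart laws \cite{T2}.

\subsection*{Outline of the paper}
Section \ref{s2} derives the two operations from \eqref{vor}. Section \ref{s3} defines a set $\K$ of rings carrying a wave, and shows by a linear analysis how a seed is amplified into such a wave. Section \ref{s4} proves that $\K$ reproduces itself at a smaller scale. In Section \ref{s5} we return to \eqref{vor} and prove Theorem \ref{main}.

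\subsection*{Notations}
We write $\bx=(x,y,z)=(x',z)$, and $a\wedge b=a_1b_2-a_2b_1$ for horizontal vectors. $G_\sigma$ is the centered Gaussian density on $\R$ with variance $\sigma^2$. $H_n$ is the Hilbert transform in the direction $n$, normalized by $H_n\partial_n=|\partial_n|$, and $H=H_{e_3}$. We fix $\gamma=\frac{11}{10}$ and $\theta=\frac1{20}$, and set
\[
\|f\|_{k,\beta}=\max_{|\alpha|\le k}\sup\jb{\bx}^\beta|\partial^\alpha f|,\qquad\|f\|_k=\|f\|_{k,\gamma}.
\]
$\X^k$ is the space of divergence-free fields with $\|\cdot\|_k<\infty$, and $\X^\infty=\bigcap_k\X^k$.

Equation \eqref{vor} makes sense for any positive $h$, and multiplying $h$ by a scalar is a change of time. Under $\bx=\bx_0+L\tilde\bx$, $\det L>0$, vorticities are always transformed by $\tilde\omega=(\det L)L^{-1}\omega$. This preserves \eqref{vor}, with $\tilde h=L^{-1}hL^{-\top}$. Since $\gamma>1$, $K_h$ maps $\X^0$ to $L^\infty$. Hence, for $h(t)$ in a compact set of positive matrices, the mild formulation shows that \eqref{vor} is locally well posed in $\X^0$, is smoothing, and depends continuously on the datum and on $h\in L^1_t$.

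\section{The limit of a strong deformation}\label{s2}

We call \emph{operations} the diffusions $e^{\tau\partial_e^2}$, $\tau\ge0$, and the shears $\Sh(e,n,s)$, $s\ge0$, defined for independent vectors $e,n$ by
\begin{equation}\label{shear}
\omega\mapsto\big(\omega+(\omega\cdot\nabla\varphi)e\big)(\bx-\varphi e),\qquad\varphi=sH_n\int_\R\omega(\bx+re)\cdot(n\times e)\,dr .
\end{equation}
If $\omega=\nabla\times a$, the integral is the $n$-derivative of the circulation of $a$ along the line $\bx+\R e$. The displacement $\varphi$ is bounded and constant on such lines. The operations are covariant under affine maps and preserve bounded sets of $\X^\infty$. Since $e\times\omega$ is merely transported,
\begin{equation}\label{flux}
\Sh\omega-\omega=\nabla\times\int_0^1(\varphi e\times\omega)(\bx-r\varphi e)\,dr .
\end{equation}

Let $h_\delta=\operatorname{diag}(\delta^2,\delta^2,1)$, $U_\delta=\delta^{-1}K_{h_\delta}$, $R=\nabla'/|D'|$ and $\varpi=(-\omega_2,\omega_1)$. Put $U_0\omega=-\frac12\big(R\cdot\int\varpi\,dz\big)e_3$.

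\begin{lemma}\label{limit}
Let $\kappa,\nu\in[0,1]$ and consider, on a bounded time interval,
\[
\partial_t\omega=\nu\Delta_{h_\delta}\omega+\kappa\nabla\times(U_\delta\omega\times\omega),
\]
with datum in a bounded set of $\X^\infty$. Let $\omega^0(t)$ be obtained from the datum by the diffusion $e^{\nu t\partial_z^2}$ and by the transport in \eqref{shear} with $\varphi e=\kappa tU_0\omega(0)$. For small $\delta$ the solution exists and, uniformly,
\begin{equation}\label{conv}
\|\omega-\omega^0\|_{k,\gamma-\theta}\le C_k\delta^\theta,\qquad\|\omega\|_k\le C_k,\qquad|\nabla^kU_\delta\omega|\le C_k\jb{\delta\bx}^{-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
With $P=e^{-\delta|z-z'||D'|}$, the Fourier transform in $x'$ gives
\[
(U_\delta\omega)_3=-\frac12\int PR\cdot\varpi\,dz',\qquad(U_\delta\omega)'=-\frac\delta2\int P\big(\sgn(z-z')\varpi+\delta R^\perp\omega_3\big)dz'.
\]
The operators $e^{-s|D'|}R$ have Calder\'on-Zygmund kernels, uniformly in $s$, and their $s$-derivative is $-e^{-s|D'|}\nabla'$. So, with a fixed loss of derivatives, $U_\delta$ is bounded from fields of weight $\gamma-\theta$ to $C^k$, and $(U_\delta\omega)'$ is $O(\delta)$. For the weight $\gamma$ we also get $|\nabla^k(U_\delta-U_0)\omega|\lesssim(\delta\jb\bx)^\theta$ and the last bound in \eqref{conv}. Finally, because $\big||z-z'|-|z|\big|\le|z'|$,
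\begin{equation}\label{xray}
U_\delta\omega=-\tfrac12\Big(e^{-\delta|z||D'|}R\cdot\int\varpi\,dz'\Big)e_3+O(\delta^{\theta/2}\|\omega\|).
\end{equation}
Here and below $\|\cdot\|$ is a norm $\|\cdot\|_{k,\gamma-\theta}$, and $k$ may increase by a fixed amount in each inequality.

The field $\omega^0$ solves the equation with $\delta=0$, since $\int\varpi\,dz$ is then conserved. Define $\omega^{j+1}$ by the linear equation with velocity $u=U_\delta\omega^j$ and the given datum. Each $\omega^j$ is bounded in $\X^\infty$. The differences $d_j=\omega^j-\omega^{j-1}$ satisfy $\|d_1\|\lesssim\delta^\theta$ and $\|d_{j+1}\|\lesssim\sup_t\|U_\delta d_j\|_{C^k}$. For $\omega=\omega^{j+1}$,
\[
(\partial_t-\nu\delta^2\Delta')\int\omega'\,dz=\kappa\int\big(\omega\cdot\nabla u'-u'\cdot\nabla'\omega'-\omega'\,\nabla'\cdot u'\big)dz ,
\]
and every term on the right contains $u'=O(\delta)$. Taking differences and using \eqref{xray}, we find $\|d_{j+2}\|\lesssim\delta^{\theta/2}\sup_t(\|d_{j+1}\|+\|d_j\|)$. Thus $\omega^j=\omega^0+O(\delta^\theta)$, and for large $j$ it solves the nonlinear equation up to any given power of $\delta$.

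In the variables $(x'/\delta,z)$, the field $(\omega',\delta\omega_3)$ solves the Euclidean vorticity equation with viscosity $\nu$ and coupling $\kappa$. Use the space $C^{k,1/2}$ with the transformed weight $\jb{\bx}^{\gamma-\theta}$. The Biot-Savart operator maps it to $C^{k+1,1/2}$ with norm $O(|\log\delta|)$. Gronwall's inequality therefore amplifies the residual of $\omega^j$ by at most $\delta^{-C}$, with $C$ independent of $j$. Taking $j$ large gives existence and the first bound in \eqref{conv}. The velocity is then bounded in $C^k$, and the linear equation for $\omega$ gives the second bound.
\end{proof}

If $\kappa\to0$ with $\delta$, the velocity tends to $0$ in $C^k$, and $\omega$ converges to the diffusion in $\X^k$ itself.

After a linear change of variables, the lemma applies to $h=e\otimes e+\delta^2h'$, where $h'$ is positive on a plane transversal to $e$. The limit displacement is then an average of the displacements in \eqref{shear} over directions $n$ in that plane. As $h'\to n\otimes n$ the average concentrates at $n$. The Hilbert transform of a smooth function decaying like $\jb{x'}^{1-\gamma}$ depends continuously on the direction, uniformly in $x'$. Hence each shear \eqref{shear} is a limit of such averaged shears in $\X^k$, uniformly on bounded sets of $\X^\infty$.

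\section{Analysis of the linearized operator}\label{s3}

The result of this section is Proposition \ref{amp}, which amplifies a seed into a wave of a prescribed form. The construction involves constants
\[
s_0,\quad\eta,\quad\sigma,\quad\rho,\quad(K_k)_{k\ge0},\quad m,\quad\eps,\quad N,
\]
fixed in this order. The constants $\eta,\rho,\eps$ are small and the others are large, each in terms of the preceding ones. The implicit constants in $O(\eta)$ and $O(\rho)$ depend only on earlier constants.

\subsection{Rings and waves}
Let $b_*=\nabla\times(e^{-x^2/4-(y^2+z^2)/2}e_2)$. Its third component is $f(x)g(y)g(z)$, with $f=\partial_xe^{-x^2/4}$ and $g(y)=e^{-y^2/2}$. Put
\[
M_\rho=\jb{(\rho^{2/5}x,\,y,\,\rho^{3/5}z)}^{-\gamma},\qquad M=\jb\bx^{-\gamma}+\rho^{1/4}M_\rho .
\]
A divergence-free field $b$ is a \emph{ring} if
\begin{equation}\label{ring}
|\partial^\alpha(b-b_*)|\le\eta\jb\bx^{-3}+\rho^{1/4}M_\rho,\qquad|\alpha|\le2 .
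\end{equation}
The last term accommodates the remains of earlier generations.

Waves are described in the variable $Z=Nz$. We write $D=-i\partial_Z$, and $k$ for the corresponding frequency. In the variables $(x',Z)$ a vorticity has components $(\Omega,\omega_z)$, with $\Omega=\omega'/N$. For a function $\psi$ set
\[
\tn\psi_j=\max_{|\alpha|\le j}\,\sup_{x',a}\,\jb{(x',a)}^\gamma\Big(\int_{|z-a|\le1}|\partial_{x',Z}^\alpha\psi|^2dZ\Big)^{1/2},
\]
and let $[\psi]_j$ be the same norm without the weight. For a vorticity, $\tn\cdot_j$ is applied to $(\Omega,\omega_z)$. The norm $\tn\cdot_{(r)}$ is $\tn\cdot_0$ for functions holomorphic in $x'$, with the supremum taken over $|\Im x'|\le r$.

A \emph{kick} with direction $e\in\mathbb S^1$, slope $\varkappa$ and strength $s$ is the shear $\Sh((e,\varkappa),e_3,s)$ in the variables $(x',Z)$. Its displacement is
\begin{equation}\label{kick}
\xi=sH\int(e\wedge\Omega)(x'+re,Z+\varkappa r)\,dr,\qquad[\xi]_j\le Cs\tn\Omega_j .
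\end{equation}
On lines at distance $d$ from the $Z$-axis the bound improves by $\jb d^{-\theta}$. Suppose $(\Omega,\omega_z)=\zeta e_3+W$, where $\zeta=b_z$ for a ring $b$. By Taylor's formula, a kick adds
\begin{equation}\label{lin}
\zeta\,\partial_Z\xi\,(e,\varkappa)-\xi\,\big((e,\varkappa)\cdot\nabla\zeta\big)e_3
\end{equation}
up to an error bounded in $\tn\cdot_j$ by $C\|\xi\|_{C^{j+2}}(\tn W_{j+2}+[\xi]_{j+2})$, provided $\|\xi\|_{C^{j+2}}$ is small.

We let $\K$ be the set of $\omega=b+w\in\X^m$ such that $b$ is a ring, $\|b\|_m\le K_m$, and $w$ is a \emph{wave} in the following sense. There exist $|z_0|\le\frac12$, $k_0\in[\frac12,2]$, a real function $p(y)$ with $|p-g|\le\frac14$ and $\|p\|_{C^j}\le K_j$ for $j\le m$, and a complex function $u(Z)$ with $\|u\|_{L^2}=1$ and $\|u\|_{H^m}\le K_m$, such that
\begin{gather}
\|\min(|z-z_0|,1)u\|_{L^2}+\|(D-k_0)u\|_{L^2}\le\eps,\label{w1}\\
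\tn w_m\le K_mN^{-1/3},\qquad\Big[N^{1/3}H\!\int\frac{w_y}N\,dx-\Re(pu)\Big]_0\le\eps,\label{w2}\\
\|e^{\partial_z^2/2}w\|_0\le\eps .\label{w3}
\end{gather}
By \eqref{w1} and the Gagliardo-Nirenberg inequality, $\|u\|_{L^\infty}\lesssim\sqrt\eps$.

\subsection{The operator with frozen coefficients}
In the rest of this section $b$ satisfies \eqref{ring} with half of the right-hand side. We also assume that $b$ is holomorphic in $|\Im\bx|\le2$, and bounded there by $C(\rho)\jb\bx^{-\gamma}$.

A \emph{period} consists of $e^{\tau\partial_Z^2}$, followed by two kicks of slope $0$ and strength $s_0$, first in the direction $e_2$ and then in the direction $e_1$. Freeze $\zeta=b_z(\cdot,z)$ at a height $z$, and let $T(z,k)$ be the action of a period, computed from \eqref{lin}, on perturbations proportional to $e^{ikZ}$. The displacements depend only on $\mathsf P(y)=\int\Omega_y\,dx$ and $\mathsf Q(x)=\int\Omega_x\,dy$. On this pair $T$ acts by
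\[
e^{-\tau k^2}\begin{pmatrix}1&-s_0|k|B'\\ s_0|k|B&1-s_0^2k^2BB'\end{pmatrix},\qquad B\mathsf P=\int\zeta\mathsf P\,dy,\quad B'\mathsf Q=\int\zeta\mathsf Q\,dx .
\]

Consider $\mathsf L=B'B$ on bounded continuous functions. We have $\int M_\rho\,dy\le C$ and $\int M_\rho\,dx\le C\rho^{-2/5}$. So \eqref{ring} gives
\[
\mathsf L=g(z)^2\|f\|_{L^2}^2\,g\otimes g+O(\eta+\rho^{1/10}),
\]
together with two $z$-derivatives. For $|z|\le1$, $\mathsf L$ therefore has a simple leading eigenvalue $\nu(z)$, and the rest of its spectrum is $O(\eta)$. The function $\nu$ has a unique, nondegenerate maximum at a point $z_*=O(\eta)$. For $|z|\ge1$ the norm of $\mathsf L$ is at most $\nu(z_*)/2$. The leading eigenfunction $p_z$ and a suitable multiple $q_z$ of $Bp_z$ are real, with $p_z=g+O(\eta)$ and $q_z=f+O(\eta)$. They are integrable, since the symmetric kernel of $\mathsf L$ has the same structure on $L^1$.

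The spectrum of $e^{\tau k^2}T$ consists of $1$ and of the roots of $\lambda^2-(2-s_0^2k^2\nu)\lambda+1$, for $\nu$ in the spectrum of $\mathsf L$. When $s_0^2k^2\nu(z)>4$, the leading eigenvalue of $T$ is $-\lambda(z,k)$, where
\[
\lambda(z,k)=e^{-\tau k^2}\mathsf r(s_0^2k^2\nu(z)),\qquad\mathsf r(a)=\tfrac12\big(a-2+\sqrt{a^2-4a}\big).
\]
For $k$ near $1$ its left eigenfunctional is
\begin{equation}\label{ell}
\ell_{z,k}=\int q_z\mathsf Q\,dx+c_{z,k}\int p_z\mathsf P\,dy,\qquad|c_{z,k}|\le1 ,
\end{equation}
which is smooth in $(z,k)$ and independent of $\tau$. The $\mathsf P$-component of the right eigenvector is a nonzero multiple of $p_z$.

The function $\log\mathsf r$ is increasing and concave. Hence, given $k_0\in[0.9,1.1]$, there is $\tau$ of order one such that $\lambda$ attains its maximum $\lambda_*\simeq s_0^2$ exactly at $(z_*,\pm k_0)$. Put $\bar\lambda=\max(\lambda,0.7\lambda_*)$, and $\bar\lambda=0.7\lambda_*$ where $\lambda$ is undefined. The entries of $T^j$ are polynomials in $\mathsf L$ composed with fixed bounded operators. So, for $s_0$ large and $\eta\ll s_0^{-2}$,
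\begin{equation}\label{power}
\|T(z,k)^j\|\le C(\rho)\bar\lambda(z,k)^j
\end{equation}
on weighted functions holomorphic in $|\Im x'|\le r\le1$. At $(z_*,k_0)$, the part of $T^j$ complementary to the leading eigenvalue is $O(\lambda_*^{j/2})$.

\subsection{Amplification of a seed}
Fix a smooth $\chi\ge0$ supported in $[0.9,1.1]$ and equal to $1$ on $[0.95,1.05]$. Fix a smooth $\tilde\chi$ supported in $[\frac12,2]$ and equal to $1$ on $[0.8,1.2]$. A vorticity $w$ is an \emph{$\eps_1$-seed} on $b$ if $\tn w_{(1)}\le N^{10}$ and, for some $z_0$ with $|z_0-z_*|\le\eps_1$, the number $\Sigma=(\chi(D)\ell_{z_0,D}w)(Nz_0)$ satisfies
\begin{equation}\label{seed}
|\Sigma|\ge N^{-2},\qquad\tn{1_{|Z-Nz_0|\le N^\theta}\,\tilde\chi(D)w}_{(1)}\le N^{1/2+2\theta}|\Sigma| .
\end{equation}

\begin{proposition}[amplification]\label{amp}
There are constants $K_k$, depending only on $\rho$, with the following property. Given $m$ and $\eps$ there is $\eps_1>0$ such that, for large $N$, the following holds. Let $w$ be an $\eps_1$-seed on $b$, and let $\omega_A=b+Aw+O(A^2N^{10})$ in $\tn\cdot_{(1)}$ for $0<A\le N^{-20}$. Then, for a suitable $A$, $O(\log N)$ periods map $\omega_A$ to an element of $\K$. This element is bounded in $\X^{m+2}$, and a ball of $\X^m$ around it lies in $\K$. These bounds are uniform in $b$ and $w$.
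\end{proposition}

\begin{proof}
We shall choose $\eps_2$, $\eps_1$, $C_1$ in this order. Let $n_0=\lceil C_1\log N\rceil$. At step $j\le2n_0$ we measure perturbations in $\tn\cdot_{(r_j)}$, $r_j=1-j/(4n_0)$, and drop the index.

Let $b_j$ be the image of $b$ after $j$ periods. Since $b'/N=O(1/N)$, Cauchy's estimates on slowly shrinking strips show that its displacements are $O(n_0^C/N)$, and that $b_j=b+O(n_0^C/N)$. A perturbation $w_j$ of $b_j$ evolves by
\begin{equation}\label{step}
w_{j+1}=\mathcal T_jw_j+O(n_0^C\tn{w_j}^2),\qquad\mathcal T_j=T(z,D)+O(n_0^C/N).
\end{equation}
Here the diffusion at the start of a period pays for the $Z$-derivatives, and the loss of radius pays for the $x'$-derivatives.

The linear operator $\mathcal T_j$ is built from Fourier multipliers in $Z$ and from operators in $x'$ that depend analytically on $Z/N$. Up to errors $O(N^{-\infty})$, it therefore moves frequencies by at most $N^{-1/2}$. On frequencies in a compact subset of $\R\setminus\{0\}$, it moves $Z$ by at most $N^{\theta/2}$. Products of $2n_0$ such operators have norm at most $N^C$, so these errors stay negligible. We call this property pseudolocality.

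\smallskip\noindent\emph{Step 1: upper bounds.} Given $\delta_1>0$, split the $(z,k)$-plane by a smooth partition of unity into finitely many cells. These are small cells covering a large compact set away from $k=0$, and the three regions where $|k|$ is small, $|k|$ is large, and $|z|$ is large. By pseudolocality, a function localized in a cell stays in a slightly larger one. On a small cell, a block of a fixed number of periods is close in norm to the same power of a frozen $T$, so \eqref{power} applies. On the other three regions the horizontal part of a period has norm at most $2$, and the third component does not feed back. Hence, for a function localized in a cell and $i\le j\le2n_0$,
\begin{equation}\label{upper}
\tn{\mathcal T_{j-1}\cdots\mathcal T_i\,\psi}\le C_{\delta_1}\big(\sup_{\rm cell}\bar\lambda+\delta_1\big)^{j-i}\tn\psi .
\end{equation}

\noindent\emph{Step 2: lower bound.} Let $w_j^L=\mathcal T_{j-1}\cdots\mathcal T_0w$ and $a_j=\tn{w^L_j}$. Split $\chi$ into pieces $\chi_i$ of width $\delta_1$. One of them contributes $\Sigma_i$ to $\Sigma$, with $|\Sigma_i|\gtrsim\delta_1|\Sigma|$. Let $k_0$ be its center; this fixes $\tau$. Consider the functional
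\[
\Sigma^j(\psi)=\big(\chi_i(D)(-\lambda(z_0,D))^{-j}\ell_{z_0,D}\psi\big)(Nz_0).
\]
It satisfies $\Sigma^j(T(z_0,D)^jw)=\Sigma_i$. By pseudolocality, only the part of $w$ with $|Z-Nz_0|\le N^\theta$ and $k=k_0+O(\delta_1)$ contributes to this identity and to $\Sigma^j(w_j^L)$. On that part $\mathcal T_j=T(z_0,D)+O(N^{-1+2\theta})$. Take $\delta_1\le\eps_1$ so small that $(1+C\delta_1)^{2n_0}\le N^\theta$. Duhamel's formula, \eqref{upper} and \eqref{seed} give
\[
|\Sigma^j(w^L_j)-\Sigma_i|\le N^{-1+4\theta}N^{1/2+2\theta}|\Sigma|=o(|\Sigma_i|).
\]
Consequently
\begin{equation}\label{lower}
a_j\ge N^{-3}(\lambda_*-C\eps_1)^j,\qquad j\le2n_0 .
\end{equation}

\noindent\emph{Step 3: shape of the amplified seed.} Choose $\eps_1$ so small that $\bar\lambda\le\lambda_*-(C+3)\eps_1$ outside the $\eps_2$-neighborhood of $(z_*,\pm k_0)$, and then choose $C_1$ large. By \eqref{upper} and \eqref{lower}, for $n_0/2\le j\le2n_0$ the function $w_j^L$ is localized in the $2\eps_2$-neighborhood, up to $N^{-3}a_j$. Let $n$ maximize $a_j\lambda_*^{-3j/4}$ over $j\le2n_0$. The same two bounds give $n\ge n_0$, and by definition
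\begin{equation}\label{record}
a_j\le\lambda_*^{-3(n-j)/4}a_n,\qquad j\le n.
\end{equation}

For a fixed $j_1$, the last $j_1$ periods act on positive frequencies as $T(z_*,k_0)^{j_1}+O_{j_1}(\eps_2)+o(1)$. By \eqref{record}, the complementary spectral part contributes $O(\lambda_*^{-j_1/4}a_n)$. Take $j_1$ large and then $\eps_2$ small. Up to an arbitrarily small multiple of $a_n$, $w_n^L$ is then the real part of the leading eigenvector times a function of $Z$ localized near $(z_*,k_0)$. The $L^2$ norm of this function is comparable to $a_n$, with constants depending only on $\rho$. Applying the last period once more, with a fixed loss of radius, gives $\tn{w_n^L}_k\le C_k(\rho)a_n$.

We can therefore choose $A\simeq N^{-1/3}/a_n$ so that $Aw_n^L$ satisfies \eqref{w1} and \eqref{w2} with $\eps/2$, $p=p_{z_*}$ and $z_*$ in place of $z_0$. By \eqref{lower}, $A\le N^3\lambda_*^{-0.99n}$, which is below $N^{-20}$ for large $C_1$.

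\smallskip\noindent\emph{Step 4: nonlinear terms.} Put $E_j=Aa_n\lambda_*^{-3(n-j)/4}\lesssim N^{-1/3}$. The linear propagator from step $i$ to step $j$ is bounded by $C\lambda_*^{1.01(j-i)}$, whereas $E_i^2$ grows like $\lambda_*^{1.5i}$. The initial error $A^2N^{10}$ is negligible by the bound on $A$. Induction in \eqref{step} gives $\tn{w_j-Aw_j^L}\lesssim n_0^CN^{-1/3}E_j$. So $w_n$ satisfies \eqref{w1} and \eqref{w2}, the higher norms being obtained from the last period as before.

For any vorticity, $\|e^{\partial_z^2/2}\psi\|_0\lesssim N^{1/2}\tn\psi_0$. The low frequencies of $Aw_n^L$ are $O(N^{-3})$, and the nonlinear error is $O(n_0^CN^{-2/3})$. This proves \eqref{w3}. Finally $b_n=b+o(1)$ satisfies its conditions with room to spare, so it can absorb a small ball of $\X^m$.
\end{proof}

\section{Nonlinear reproduction}\label{s4}

Let $c_0=2\sqrt\pi$, and let
\[
\omega_{\rm thin}=\nabla\times\big(c_0e^{-|x'|^2/2}NG_1(Nz)\,e_3\big).
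\]
This is a Gaussian vortex ring, flattened in $z$.

\begin{proposition}[one generation]\label{gen}
For every $\omega\in\K$ there is a finite sequence of operations whose result, written in the coordinates $\tilde\bx$ defined by
\begin{equation}\label{frame}
\bx=\bx_*+(\rho\tilde z,\ \rho\tilde x,\ \sigma\tilde y),
\end{equation}
belongs to $\K$. The result is bounded in $\X^{m+2}$, and an $\X^m$-ball of fixed radius around it lies in $\K$. The number of operations, their parameters and $\bx_*$ are bounded uniformly in $\omega$. The same holds for $\omega=\omega_{\rm thin}$, with $\rho$ replaced by $1$ in \eqref{frame}.
\end{proposition}

The proof has two parts. The wave first generates a smaller ring. That ring then converts the wave into a seed, to which Proposition \ref{amp} applies.

\subsection{The mean flow of the wave}
Let $\omega=b+w\in\K$ and $\zeta=b_z(\cdot,z_0)$. We begin with a model in which $u$ is replaced by $e^{ik_0Z}$ and $\Omega=\Re(ik_0\zeta\,\Xi\,u)$, with $\Xi:\R^2\to\mathbb C^2$. By \eqref{kick} and \eqref{lin}, a kick acts in the model by
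\[
\Xi\mapsto\Xi+\xi_0e,\qquad\xi_0(x')=sk_0\int(\zeta\,e\wedge\Xi)(x'+re)\,e^{ik_0\varkappa r}\,dr .
\]
To a sequence of kicks we attach the density
\begin{equation}\label{dens}
\mathcal D=-\frac{k_0}2\sum_{\rm kicks}\zeta\,\Im(\bar\xi_0\;e\wedge\Xi).
\end{equation}
By \eqref{ring}, $\zeta$ has a unique, nondegenerate maximum at a point $x_*'=(x_*,y_*)$ near $(-\sqrt2,0)$, and $|\zeta|<\frac12$.

\begin{lemma}\label{model}
There are $\Lambda>0$ and a sequence of kicks, with number and parameters bounded in terms of $\rho$, such that starting from $\Xi=\Lambda p\,e_1$ we obtain
\begin{gather}
\big|e^{\rho^2\Delta'/4}(\mathcal D-2\pi c_0\rho^2\delta_{x_*'})\big|\le C\rho\,M(x',0),\label{m1}\\
e^{\rho^2\Delta'/2}(\zeta\,\Xi_1)=c_1\big(e^{-|x'-x_*'|^2/2\rho^2}+O(\rho)\big).\label{m2}
\end{gather}
Here $C$ is absolute, and $c_1$ is real with $|c_1|\ge c(\rho)>0$.
\end{lemma}

\begin{proof}
Apply the kicks with direction $e$, slopes $2\pi j/(k_0P)$ and strengths $s(1-|j|/J)/(k_0P)$, for $|j|<J$. They do not change $e\wedge\Xi$. Together they convolve $s\zeta\,e\wedge\Xi$, along lines, with the Fej\'er kernel of period $P$. This kernel is real, so the block contributes nothing to $\mathcal D$ if $\Xi$ is real. As $P\to\infty$ and $J/P\to\infty$, the block converges locally uniformly to the \emph{local kick}
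\[
\Xi\mapsto\Xi+s\zeta(e\wedge\Xi)e .
\]
Throughout, the displacement is uniformly $O(\jb d^{-\theta})$ on lines at distance $d$ from the origin. Letting $s\to\infty$ and dividing by $s$, we also approximate the \emph{strong kick} $\Xi\mapsto\zeta(e\wedge\Xi)e$; the factor is absorbed in $\Lambda$. Each term of $\mathcal D$ is $\zeta$ times a product of displacements in two different directions. It is therefore uniformly $O(\jb{x'}^{-\gamma-\theta})$, and the approximations converge in the norms of \eqref{m1} and \eqref{m2}. So we may use local and strong kicks freely.

Start from $\Xi=a\,e_1$. Apply the local kick along $e_2$ with $s=1$, then strong kicks along $(1,1)$ and along $e_1$. Up to a constant factor, this multiplies $a$ by $\zeta^2(1+\zeta)$. That function has its unique maximum at $x_*'$; the factor $1+\zeta$ excludes the minimum of $\zeta$. After $n$ repetitions, $a$ is a multiple of $(\zeta^2(1+\zeta))^np$. It concentrates at $x_*'$ as $n\to\infty$, because $p(y_*)>0$. Put $\alpha=\zeta^2a$ and $\bar\alpha(y)=\int\alpha\,dx$.

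Next apply the local kick along $e_2$ with $s=1$, then the ordinary kick along $e_1$ with $\varkappa=0$ and $sk_0=1$, and then the local kick along $e_2$ again. We get
\[
\Xi_1=a-\bar\alpha,\qquad\Phi:=\zeta\,\Xi_2=-2\alpha+\zeta^2\bar\alpha .
\]
So far everything is real and $\mathcal D=0$. The last kick is along $e_1$, with $sk_0=1$ and $k_0\varkappa=\kappa=\pm\frac12$. It gives
\[
\mathcal D=\frac{k_0}2\,\Phi(x,y)\int\Phi(\tilde x,y)\sin\kappa(\tilde x-x)\,d\tilde x .
\]
Divide by $\frac{k_0}2\int\bar\alpha^2dy$ and let $n\to\infty$. The part in which the first factor is $-2\alpha$ converges to $-2\mathsf J\delta_{x_*'}$, where
\[
\mathsf J=\int\zeta^2(x,y_*)\sin\kappa(x-x_*)\,dx .
\]
The other part is asymptotically a measure on the line $y=y_*$ with density $O(\zeta^2)$.

For $b=b_*$, $\mathsf J$ is a positive multiple of $(1-\kappa^2)\sin(\sqrt2\kappa)$. For a general ring it differs from this by $O(\eta+\rho^{1/10})$. Choose the sign of $\kappa$ so that $\mathsf J<0$, and choose $\Lambda$ so that the point mass equals $2\pi c_0\rho^2$. After smoothing at scale $\rho$, the line measure is $O(\rho M)$. This proves \eqref{m1} for large $n$.

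Finally, $\zeta\Xi_1$ is the sum of $\zeta a$, which is asymptotically a point mass, and of a line measure whose density is bounded by a multiple of that mass. This gives \eqref{m2}.
\end{proof}

We now fix $m$, large in terms of the number of kicks. Apply to $\omega$ the kick with direction $e_1$, slope $0$ and strength $\Lambda N^{1/3}$, then the kicks of Lemma \ref{model}, and then $e^{\rho^2\Delta'/2}$. Pass to the coordinates $((x'-x_*')/\rho,\,z-z_0)$ and call the result $\omega_1$. Below, $o(1)$ refers to $\eps\to0$ and $N\to\infty$, uniformly on $\K$.

\begin{lemma}\label{birth}
The field $\omega_1$ has the following properties.
\begin{enumerate}
\item[(a)] $e^{\sigma^2\partial_z^2/2}\omega_1=\nabla\times(c_0e^{-|x'|^2/2}G_\sigma(z)e_3)+r$. The remainder $r$ is entire, and on every complex strip $|r|\le C(\sigma)\rho\,M(\rho x,\rho y,z)$, with $M$ evaluated at the real parts.
\item[(b)] The components of $\omega_1/N$ are entire in $x'$. They are bounded in $\tn\cdot_6$ on every horizontal complex strip, independently of $\eps$ and $N$.
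\item[(c)] Locally uniformly in $x'$, and in $L^2(dZ)$,
\[
(\omega_1)_x/N=\Re\big(c_2(e^{-|x'|^2/2}+O(\rho))\,u_1\big)+o(1),
\]
where $u_1$ is a translate of $iu$, and $c_2$ is real with $|c_2|\ge c(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Initially $(\Omega,\omega_z)=b_ze_3+W$ with $\tn W_m=O(N^{-1/3})$, since $\tn{b'/N}_m=O(N^{-1/2})$. By \eqref{w2} and interpolation, the first displacement is $\xi_1=\Lambda\Re(pu)+o(1)$ in $[\cdot]_{m-1}$. We claim that, with a fixed loss of derivatives at each kick,
\begin{equation}\label{ind}
\Omega=b_z\sum_{i\le j}\partial_Z\xi_i\,e^{(i)}+o(1)\quad\text{in }\tn\cdot,\qquad\xi_j=\Re(\xi_{0,j}u)+o(1),\qquad\|\xi_j\|_{C^k}=o(1).
\end{equation}
Here $e^{(i)}$ is the direction of the $i$-th kick and $\xi_{0,j}$ is the model displacement. The second relation holds in $[\cdot]$, locally uniformly in $x'$.

Indeed, the first and third relations at step $j$, together with \eqref{lin}, keep $W$ bounded. The tails of the line integral \eqref{kick} are uniformly small. On a bounded segment, \eqref{w1} allows us to replace $z$ by $z_0$ and $D$ by $k_0$. This gives the second relation at step $j+1$. The third follows from $\|u\|_{L^\infty}=o(1)$ and from the decay in \eqref{kick} on distant lines. The first then follows from \eqref{lin}. This proves \eqref{ind}, and (b) and (c) follow from it and from \eqref{m2}.

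By \eqref{flux}, the $j$-th kick adds the curl of a potential $\mathcal A$. The horizontal components of $\mathcal A$ are bounded by $C|\xi_j|(|\omega_z|+|\Omega|)$, evaluated at displaced points. After diffusion in $z$ they are $O(N^{-1/2})\jb\bx^{-\gamma}$. For the vertical component, $\mathcal A_z\,dz=\xi_j\,(e^{(j)}\wedge\Omega)\,dZ$, up to a displacement $o(1)$.

For bounded $x'$, \eqref{ind} and \eqref{w1} show that this measure concentrates at $z_0$, with mass equal to the $j$-th term of \eqref{dens}. For large $x'$, the first relation in \eqref{ind} expresses it through products of displacements in two different directions. Its mass on unit intervals is then at most $C\jb\bx^{-\gamma}(\jb{x'}^{-\theta}+o(1))$. Using also \eqref{w3}, we see that the kicks followed by $e^{\partial_z^2/2}$ produce
\[
e^{\partial_z^2/2}b+o(1)\jb\bx^{-\gamma}+\nabla\times\big(\mathcal D(x')G_1(z-z_0)e_3+o(1)\jb\bx^{-\gamma}\big).
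\]
Now use \eqref{m1} and $|b|\le CM$. The horizontal rescaling multiplies $b$ by $\rho$ or $\rho^2$, and leaves the vertical potential unchanged. The remaining diffusions give the analytic bounds. This proves (a).
\end{proof}

The field $\omega_1=\omega_{\rm thin}$ also satisfies (a) and (b). For it we set $k_0=1$, and (c) is replaced by the identity $(\omega_1)_x/N=-c_0ye^{-|x'|^2/2}G_1(Z)$.

\subsection{The secondary oscillation}
We now complete the proof of Proposition \ref{gen}, starting from $\omega_1$.

\smallskip\noindent\emph{Step 1: the new ring.} Let $n=(1,1,0)/\sqrt2$ and apply $\Sh(e_3,n,t)$. The displacement is $t\phi$, where $\phi$ depends only on vertical line integrals. These are unchanged by diffusion in $z$. By (a), the contribution of $r$ to them is $O(\rho^{1+1/4-3/5})$, and the Hilbert transform costs a factor $|\log\rho|$. Hence, on every complex strip,
\[
\phi=\phi_0+O(\rho^{1/2}),\qquad\phi_0=c_0|\partial_n|e^{-|x'|^2/2}.
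\]
The number $t$ will lie between two absolute constants. Call the sheared field $\omega_2$. Let $\mathcal H$ denote $e^{(\partial_y^2+\sigma^2\partial_z^2)/2}$ followed by the change $(x,y,z)=(\tilde z,\tilde x,\sigma\tilde y)$, and put $b=\mathcal H\omega_2$.

Diffusion in $z$ commutes with the shear, so $b$ can be computed from (a). The main term gives $b_*+O(\sigma^{-1})\jb{\tilde\bx}^{-3}$; this is why $c_0=2\sqrt\pi$. The remainder is bounded, with its derivatives, by $C(\sigma)$ times
\[
\rho\jb{(\rho\tilde x,\tilde y,\rho\tilde z)}^{-\gamma}+\rho^{5/4}\jb{(\rho\tilde x,\rho^{3/5}\tilde y,\rho^{7/5}\tilde z)}^{-\gamma}
\le\big(\rho^{1-3\gamma/5}+\rho^{5/4-4\gamma/5}\big)M_\rho(\tilde\bx).
\]
The two exponents are $0.34$ and $0.37$. So, for $\sigma$ large and then $\rho$ small, $b$ satisfies the assumptions of Section \ref{s3}. Let $z_*$ and $\ell$ be the objects attached to it there.

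\smallskip\noindent\emph{Step 2: critical points.} The Fourier transform and Kummer's identity give
\[
|\partial_s|e^{-s^2/2}=\sqrt{2/\pi}\;e^{-\mathsf v}\Big(1-\sum_{j\ge1}\gamma_j\mathsf v^j\Big),\qquad\mathsf v=\frac{s^2}2,\quad\gamma_j=\frac1{(2j-1)\,j!}.
\]
Therefore $\phi_0(0,y)$ is a positive multiple of $e^{-2\mathsf v}(1-\sum\gamma_j\mathsf v^j)$, with $\mathsf v=y^2/4$. The $\mathsf v$-derivative of this function is
\[
e^{-2\mathsf v}\Big(-3+\sum_{j\ge1}\big(2\gamma_j-(j+1)\gamma_{j+1}\big)\mathsf v^j\Big),
\]
and the coefficients in the sum are positive. So $\phi_0(0,\cdot)$ has exactly three critical points, all nondegenerate: a maximum at $0$, and negative minima at $\pm y_1$.

Since $(\partial_x-\partial_y)\phi_0=(y-x)\phi_0$, the values of $\partial_x\phi_0$ at these points are $0$ and $\pm d$, with $d=y_1\phi_0(0,y_1)\ne0$. We choose $t=1/(2|d|k_0)$.

Put $\Psi(x,y)=t\phi(x,y)-\beta y$, and let $Y$ be a large absolute constant. For $x,\beta=O(\eta)$, the function $\Psi(x,\cdot)$ has three nondegenerate critical points $y_-,y_0,y_+$ in $|y|\le3Y$. Let $\Psi_-,\Psi_0,\Psi_+$ be the critical values. Then
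\begin{equation}\label{freq}
k_0|\partial_x(\Psi_+-\Psi_-)|=1+O(\eta),\qquad k_0|\partial_x(\Psi_\pm-\Psi_0)|=\tfrac12+O(\eta).
\end{equation}
For $x_0=O(\eta)$, define $\beta=\beta(x_0)=O(\eta)$ by $\Psi_+(x_0)=\Psi_-(x_0)$. It is smooth, and $\beta'=td/y_1+O(\eta)$. Since $\phi_0$ decays in $y$, we can fix $Y$ so that
\begin{equation}\label{twist}
t|\partial_x\phi(x,y)-\partial_x\phi(x,y')|\le\tfrac12|\beta'||y-y'|
\end{equation}
whenever $|x|\le1$ and either $|y-y'|\ge Y$ or $|y|,|y'|\ge Y$.

\smallskip\noindent\emph{Step 3: the seed.} Before $\mathcal H$, apply $\Sh(e,e_3,A/N)$ with $e=(0,1,\beta(x_0))$. By (b), the result is $b+Aw+O(A^2N^{10})$ in $\tn\cdot_{(1)}$, with $\tn w_{(1)}\le N^{10}$. Here, with $\psi=(\omega_1)_x/N$,
\[
w=\mathcal H\,\nabla\times(\xi e\times\omega_2),\qquad\xi=\xi(x,Z-N\beta y),\qquad\xi(x,Z)=-H\!\int\psi(x,y,Z-N\Psi)\,dy .
\]
It remains to find $x_0$, within $\eps_1$ of $z_*$, such that \eqref{seed} holds with $z_0=x_0$. The new fast variable is $Nx$, and we write $x=x_0+X/N$.

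Split $\xi=\xi^{\rm lo}+\xi^{\rm hi}$ smoothly at the $Z$-frequency $|k|\simeq c$, where $c$ is a small absolute constant. Because of the diffusion in $z$, $\xi^{\rm lo}$ interacts only with frequencies $|k|\lesssim c$ of $\omega_2$, up to $O(N^{-\infty})$. That product is holomorphic in $X$, and bounded by $N^Ce^{Cc|\Im X|}$ for $|\Im X|\le\log^2N$. Shifting the contour shows that it contributes $O(N^{-\infty})$ to $X$-frequencies in $[\frac12,2]$. So we may replace $\xi$ by $\xi^{\rm hi}$.

For a bounded smooth weight $\mathsf g(y,z)$, put
\[
\mathcal F_{\mathsf g}(x,k)=\int\widehat{\psi_{\mathsf g}}(x,y,k)\,e^{-iNk\Psi(x,y)}\,dy,\qquad\psi_{\mathsf g}=\mathsf g(y,z+t\phi)\,\psi ,
\]
so that $\hat\xi=i\sgn(k)\mathcal F_1$. By (b), $\psi_{\mathsf g}$ and its $x'$-derivatives have $L^2(dZ)$ norm $O(\jb y^{-3/5})$. The integrals below are first taken over bounded $y$; the estimates justify the passage to the limit.

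We claim that, for $|X|\le2N^\theta$,
\begin{equation}\label{ms}
\int_{|x_0-z_*|\le\eps_1}\|\xi^{\rm hi}(x_0+X/N,\cdot)\|_{L^2}^2\,dx_0\le C/N .
\end{equation}
For the part $|y|\le3Y$ of $\mathcal F_1$ this is the stationary phase bound. For the part $|y|\ge2Y$, expand the square and integrate by parts twice in $x_0$, using a smooth cutoff. By \eqref{twist} this yields the kernel $\jb{Nk(y-y')}^{-2}$, and Schur's test gives \eqref{ms}.

Let $\mathcal U(x_0)^2=\int_{|X|\le2N^\theta}\|\xi^{\rm hi}\|^2_{L^2}\,dX$. By (b) and the Cauchy-Schwarz inequality in $Z$, the norm on the left of the second inequality in \eqref{seed} is at most $C\mathcal U(x_0)+O(N^{-\infty})$. By \eqref{ms}, the mean of $\mathcal U$ over $x_0$ is $O(N^{-1/2+\theta/2})$.

\smallskip\noindent\emph{Step 4: the seed does not vanish.} The $y$- and $z$-components of $e\times\omega_2$ are $\beta(\omega_2)_x$ and $-(\omega_2)_x$. In the line integrals $\mathsf Q$ and $\mathsf P$ of $w$, only the $x$-derivatives of these two components survive. Hence \eqref{ell} gives
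\[
\Sigma=\big(\chi(D_X)\partial_XI_{\mathsf g_1}+\chi(D_X)c_{x_0,D_X}\partial_XI_{\mathsf g_2}\big)\big|_{X=0}+O(N^{-\infty}),\qquad I_{\mathsf g}=\frac1{2\pi}\int\widehat{\xi^{\rm hi}}\;\overline{\mathcal F_{\mathsf g}}\,dk .
\]
Here $\mathsf g_1=e^{\partial_y^2/2}q_{x_0}=e^{\partial_y^2/2}f+O(\eta)$, and $\mathsf g_2=\mathsf g_2(z)=O(\beta)=O(\eta)$.

Average $\Sigma$ in $x_0$ against a smooth probability density supported in $|x_0-z_*|\le\eps_1$. The result is an integral over $(x_0,X,k,y,y')$ with phase $Nk(\Psi(x,y')-\Psi(x,y))$. Consider the part where $|y|$ or $|y'|$ exceeds $2Y$, so that \eqref{twist} applies. If $|k||y-y'|$ is below a small constant, the $X$-derivative of the phase is smaller than $\frac14$, and the integral in $X$ is $O(N^{-\infty})$. Otherwise the $x_0$-derivative of the phase is at least $c'N|k||y-y'|$, and integration by parts in $x_0$ gives $O(N^{-\infty})\jb{y-y'}^{-2}$. So this part is negligible.

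In the remaining part, stationary phase gives
\[
\mathcal F_{\mathsf g}=\sum_{j\in\{-,0,+\}}\Big(\frac{2\pi}{N|k||\partial_y^2\Psi(y_j)|}\Big)^{1/2}e^{-iNk\Psi_j-i\frac\pi4\sgn(k\partial_y^2\Psi(y_j))}\;\widehat{\psi_{\mathsf g}}(x,y_j,k)+O(N^{-3/2})
\]
in $L^2(|k|\gtrsim c)$. In $I_{\mathsf g}$, the pair $(j,j')$ oscillates with $X$-frequency $k\,\partial_x(\Psi_j-\Psi_{j'})$. The diagonal pairs are removed by $\chi$. By \eqref{freq}, the pairs $(\pm,0)$ are seen only for $|k|$ near $2k_0$. In case (c) these frequencies carry a mass $o(1)$. For $\omega_{\rm thin}$ these pairs contain the factor $\psi(x_0,y_0,\cdot)=O(\eta)$.

For the pair $(+,-)$, both critical points are minima and $\Psi_+(x_0)=\Psi_-(x_0)$, so the constant phases cancel. Write $\Delta_0=|\partial_x(\Psi_+-\Psi_-)|$. Up to a complex conjugation and a real factor of fixed sign, bounded away from $0$, its contribution to $N\Sigma$ through $\mathsf g_1$ is
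\[
\big(\mathsf g_1(y_+)-\mathsf g_1(y_-)\big)\int_0^\infty\chi(k\Delta_0)\,\hat\psi(x_0,y_-,k)\,\overline{\hat\psi(x_0,y_+,k)}\,dk+o(1).
\]
The function $e^{\partial_y^2/2}f$ is odd and does not vanish at $y_1$. In case (c), the integral is $c_2^2$ times a positive constant, with relative error $O(\eta)+o(1)$. For $\omega_{\rm thin}$ it is a negative constant, with relative error $O(\eta)$. The contribution of $\mathsf g_2$ is smaller by a factor $O(\eta)$.

Thus the average of $\Sigma$ has modulus at least $c(\rho)/N$. Comparing with the mean of $\mathcal U$, we find $x_0$ such that
\[
|\Sigma|\ge c'\big(N^{-1}+N^{-1/2-\theta}\,\mathcal U(x_0)\big).
\]
This implies \eqref{seed} for large $N$. Proposition \ref{amp} now completes the proof of Proposition \ref{gen}.\qed

\section{Construction of the blow-up}\label{s5}

The cube of the linear map in \eqref{frame} is $\lambda I$, with $\lambda=\rho^2\sigma\ll1$. We apply Proposition \ref{gen} three times, and append $e^{\tau_0\Delta}$ in the final coordinates, with $\tau_0$ small. This is a \emph{cycle}. It takes $\omega\in\K$ to a field $\omega^{\rm out}$ in the coordinates $\bx=\bx_*+\lambda\tilde\bx$. The outputs are bounded in $\X^\infty$, and an $\X^m$-ball of fixed radius around each of them lies in $\K$. For inputs in a bounded set of $\X^\infty$, this remains true when the shears are replaced by sufficiently close averaged shears, as at the end of Section \ref{s2}. All constants of Sections \ref{s3} and \ref{s4} are now fixed.

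\subsection{Realization of a cycle}
We look for solutions of \eqref{vor} of the form $\delta^{-2}\omega$. By Lemma \ref{limit}, a shear is approximated by using $h=e\otimes e+\delta^2h'$ for a time of order $\delta$; this is the case $\kappa=1$, $\nu=\delta$. A diffusion is approximated by using $h=e\otimes e+\delta^6h'$; this is the case $\kappa=\delta$, $\nu=1$, with $\delta^3$ in place of $\delta$. We realize in this way all the operations of a cycle except the final $e^{\tau_0\Delta}$.

The convergence \eqref{conv} loses a little weight, so the region $|\bx|\gtrsim1/\delta$ needs separate attention. Let $R=\theta_0/\delta$ and $\Theta(s)=\min(1+s^q,\Theta_0)$. Let $\mathcal S$ be the set of $\omega\in\X^\infty$ such that
\begin{enumerate}
\item[(S1)] $\omega=\omega^\sharp$ on $|\bx|\le R$, for some $\omega^\sharp\in\K$ with $\|\omega^\sharp\|_k\le K_k^\sharp$ for all $k$;
\item[(S2)] $|\omega|\le C_0\jb\bx^{-\gamma}\Theta(|\bx|/R)$;
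\item[(S3)] $\|\omega\|_k\le K_k'$ for all $k$.
\end{enumerate}
The constants $K_k^\sharp$ and $C_0$ exceed the bounds on the outputs of a cycle by a fixed amount. The others are chosen in the order $\theta_0,q,\Theta_0,K_k',\delta$.

\begin{lemma}\label{real}
Let $\omega\in\mathcal S$ and realize, starting from $\omega$, the operations attached to $\omega^\sharp$. Let $\omega^I$ be the result in the final coordinates. Then $e^{\tau_0\Delta}\omega^I\in\mathcal S$, and this persists under perturbations of $\omega^I$ of a fixed size in $\X^0$.
\end{lemma}

\begin{proof}
We compare with the solution $\bar\omega$ that starts from $\omega^\sharp$ and uses the same metrics. The two data differ by $O(R^{-\theta})$ in the norms of weight $\gamma-\theta$. The operations are Lipschitz in these norms, with a loss of derivatives. By \eqref{conv}, the two velocities therefore differ by $o(1)$ in $C^k$ as $\delta\to0$. Here time is measured as in Lemma \ref{limit}. In particular, the velocity gradient of $\omega$ is bounded by $C\jb{\delta\bx}^{-\theta}+o(1)$, where $C$ depends only on the $K_k^\sharp$.

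The difference $\omega-\bar\omega$ solves a linear transport-diffusion equation with bounded coefficients. Its source is $o(1)\jb\bx^{-\gamma}$, and its datum is supported in $|\bx|\ge R$. By the maximum principle it is $o(1)\jb\bx^{-\gamma}$ on $|\bx|\le R/2$. On that ball, \eqref{conv} shows that $\bar\omega$ differs from the result of the exact operations by at most $C\theta_0^\theta\jb\bx^{-\gamma}$. In the final coordinates the ball contains $|\tilde\bx|\le4R$.

For small $\theta_0$, the field $E=e^{\tau_0\Delta}\omega^I-\omega^{\rm out}$ is thus small on $|\tilde\bx|\le2R$, in the weighted norms and with all its derivatives. Its potential $\int_0^1sE(s\tilde\bx)\times\tilde\bx\,ds$ is a small multiple of $\jb{\tilde\bx}^{1-\gamma}$. Cutting off this potential between $R$ and $2R$ gives (S1). We also obtain (S2) on $|\tilde\bx|\le2R$, with $C_0/2$ in place of $C_0$.

Since $|\nabla\log\Theta(|\bx|/R)|=O(\delta)$, the maximum principle gives everywhere
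\[
|e^{\tau_0\Delta}\omega^I(\tilde\bx)|\le C_2C_0\jb{\tilde\bx}^{-\gamma}\,\Theta(\lambda s),\qquad s=|\tilde\bx|/R,
\]
where $C_2$ is independent of $q$ and $\Theta_0$. Choose $q$ so that $\min(2^q,\lambda^{-q})\ge4C_2$. Then $C_2\Theta(\lambda s)\le\frac12\Theta(s)$ as long as $s\ge2$ and $1+s^q\le\Theta_0$.

For larger $s$, the quantity $\delta|\bx|\simeq\theta_0\lambda s$ is large if $\Theta_0$ is large. The velocity gradient is then small near $\bx$. So, before rescaling, the bound (S2) grows there by at most a factor $2$. The rescaling multiplies it by $\lambda^{2-\gamma}\le\frac18$. This proves (S2) with $C_0/2$. Finally, (S3) follows from (S2) and the smoothing by $e^{\tau_0\Delta}$. All these inequalities hold with room to spare.
\end{proof}

The same conclusion holds when we start from $\omega_{\rm thin}$ and use the last statement of Proposition \ref{gen}. Indeed, this datum decays rapidly and the linear equation propagates the weight $\frac32$. So \eqref{conv} gives convergence in $\X^0$ by interpolation, and (S1) holds with $\omega^\sharp=e^{\tau_0\Delta}\omega^I$.

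We now fix $\delta$. The metrics used so far lie in a compact set, and the solutions are uniformly bounded. By continuous dependence there is $\delta'>0$ such that Lemma \ref{real} applies to all data within distance $\delta'$, in $\X^0$, of $\mathcal S$ or of $\omega_{\rm thin}$. By parabolic smoothing, the corresponding fields $\omega^I$ are bounded in $\X^\infty$.

Next we realize $e^{\tau_0\Delta}$ by three diffusions, using Lemma \ref{limit} with an aspect ratio much smaller than $\delta$. The error in $\X^0$ is then less than $\delta'/2$. Finally we join the finitely many constant metrics by short smooth transitions of a fixed length. We make the metric a multiple of the original Euclidean one at both ends of the cycle. This costs less than $\delta'/2$.

In summary, the $\delta'$-neighborhood of $\mathcal S\cup\{\omega_{\rm thin}\}$ is mapped into the $\delta'$-neighborhood of $\mathcal S$. The metrics, their time derivatives, the durations and the solutions are bounded uniformly, and the durations are bounded below.

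\subsection{Proof of Theorem \ref{main}}
Let $\mathcal I=\frac12\int\bx\times\omega_0\ne0$. In the variable $\bx/\sqrt{2\tau}$, the moment expansion of the heat kernel gives
\[
e^{\tau\Delta}A\omega_0=\frac A{2\tau}\Big(\nabla\times\big((2\pi)^{-3/2}e^{-|\bx|^2/2}\,\mathcal I\big)+O(\tau^{-1/2})\Big)\qquad\text{in }\X^0 .
\]
After a rotation and a dilation of the axis of $\mathcal I$, the main term is a positive multiple of $\omega_{\rm thin}$. Take $\tau$ proportional to $A$, so that this multiple is $\delta^{-2}$. For large $A$ we are then within $\delta'/2$ of $\omega_{\rm thin}$.

For fixed $A$, Lemma \ref{limit} realizes this initial diffusion with arbitrary accuracy, by a smooth path of metrics starting at $I$. This step is stable under small perturbations of the datum in $\X^0$, which will give the last statement of the theorem.

We now iterate. The coordinates of the $n$-th cycle differ from the original ones by a translation, a fixed linear map, and the dilation $\lambda^n$. Normalize $\det h=1$ by a change of time. Then $h$ stays in a compact set, the $n$-th cycle lasts a time comparable to $\lambda^{2n}$, and $|h'|\lesssim\lambda^{-2n}$ during it. The total time $T$ is finite, and $T-t\simeq\lambda^{2n}$ during the $n$-th cycle. At the end of each cycle $h=I$. This proves (i).

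The centers of the cycles converge at the rate $\lambda^n$ to a point $\bx_0$, which we take as the origin. Put $\mathbf y=\bx/\sqrt{T-t}$ and $s=-\log(T-t)$, and set $W=(T-t)\omega$ and $U=\sqrt{T-t}\,K_h\omega$. Then $W$ is bounded in $\X^1$. Hence $|U|\le C$ and $|\nabla U|\le C\jb{\mathbf y}^{-1}$, and
\[
\big(\partial_s+\tfrac12\mathbf y\cdot\nabla+1+U\cdot\nabla-\Delta_h-|\nabla U|\big)|W|\le0 .
\]
Applied to $|\mathbf y|^{-2}-|\mathbf y|^{-5/2}$, this operator gives $\frac14|\mathbf y|^{-5/2}+O(|\mathbf y|^{-3})$, which is positive for large $|\mathbf y|$. The maximum principle yields $|W|\le C\jb{\mathbf y}^{-2}$, and the Biot-Savart law yields $|U|\le C\jb{\mathbf y}^{-1}$. These are the upper bounds in (ii).

By \eqref{ring} and \eqref{w3}, the elements of $\K$ are bounded below in $L^\infty$ on a fixed ball. So $\|\omega\|_{L^\infty}\gtrsim\lambda^{-2n}$ at the start of the $n$-th cycle, and the solution blows up at time $T$. The local theory in $L^\infty$ is uniform for $h$ in a compact set, and it gives $\|v\|_{L^\infty}\gtrsim(T-t)^{-1/2}$. Splitting the Biot-Savart integral and using $|\omega|\le C|\bx|^{-2}$, we get $\|v\|_{L^\infty}\lesssim\|\omega\|_{L^\infty}^{1/2}$. This gives the second lower bound in (ii).

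For $|\bx|\ge1$ the velocity is bounded, and its gradient is $O((T-t)^{-1/2})$, which is integrable in time. Since the datum is a Schwartz field, the maximum principle gives $|\omega|\le C|\bx|^{-4}$ there. Together with (ii), this shows that $\omega$ is bounded in $L^{6/5}$ and that $\|\omega\|_{L^2}^2\le C(T-t)^{-1/2}$. The Hardy-Littlewood-Sobolev inequality now gives (iii). The proof is complete.\qed

\end{document}
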